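\documentclass[letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\epsilon}
\newcommand{\les}{\lesssim}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}{Remark}

\title[Modified scattering for the cubic discrete NLS]{Modified scattering and its generic failure for the cubic discrete nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the non-integrable cubic discrete nonlinear Schr\"odinger equation on $\Z$. We construct a Lipschitz manifold of real codimension four of small localized data whose solutions decay like $t^{-1/2}$ and exhibit modified scattering. Every other small solution leaves the perturbative regime. It does so along a universal solution of the third order Schr\"odinger equation, at a time comparable to the inverse sixth power of its distance from the manifold. Without any smallness assumption, we show that the self-similar fronts of the linear and Ablowitz-Ladik equations cannot persist, and that modified scattering with a regular profile fails for generic data in every polynomially weighted space and in the Schwartz class.
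\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

This paper concerns localized solutions of the cubic discrete nonlinear Schr\"odinger equation
\begin{equation}\label{DNLS}
i\partial_t v_n+v_{n+1}-2v_n+v_{n-1}=\pm|v_n|^2v_n,\qquad n\in\Z,
\end{equation}
the standard model for waveguide arrays and for condensates in optical lattices.

On the line, small localized solutions of the cubic equation decay like $t^{-1/2}$ and scatter after a logarithmic phase correction \cite{HN,KP}. Ifrim and Tataru \cite{IT} extended this to general cubic equations whose dispersion relation has no inflection point. On the lattice, modified scattering is known for the integrable Ablowitz-Ladik equation, whose nonlinearity is $|v_n|^2(v_{n+1}+v_{n-1})$. Most proofs use inverse scattering; see \cite{Y,CFW}. The work closest to ours is that of Stewart \cite{St}, who gave a proof by space-time resonances which does not depend on integrability. It is natural to ask whether a theorem of this kind holds for \eqref{DNLS}.

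For the on-site nonlinearity $|v|^{p-1}v$, decay of small $\ell^1$ solutions was proved by Stefanov and Kevrekidis \cite{SK} for $p>5$ and by Mielke and Patz \cite{MP} for $p>4$. The asymptotic stability results of \cite{KPS,MiP} also require high powers. We know of no earlier global decay or scattering theorem in the cubic case.

The difficulty comes from the two inflection points of the dispersion relation. They produce linear fronts of height $t^{-1/3}$ at $n\approx\pm2t$. The Ablowitz-Ladik nonlinearity vanishes at these frequencies, and its fronts are governed by the complex mKdV equation, for which this height is critical. The fronts of \eqref{DNLS} are governed instead by
\begin{equation}\label{TNLS}
\partial_\tau U+\tfrac13\partial_y^3U=-i|U|^2U .
\end{equation}
The scaling of \eqref{TNLS} preserves $\|yU\|_{L^2}$, and the critical height is $t^{-1/2}$. Linear fronts are therefore supercritical, however small the data. They are absent if the Fourier transform vanishes at the inflection points, but the nonlinear flow does not preserve this condition.

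\subsection{Main results}

The substitution $v_n=e^{-2it}i^nu_n$, followed by complex conjugation in the focusing case, turns \eqref{DNLS} into
\begin{equation}\label{eq}
\partial_tu_n+u_{n+1}-u_{n-1}=-i|u_n|^2u_n .
\end{equation}
Write $\hat g(\xi)=\sum g_ne^{-in\xi}$. The linear flow is $S(t)=e^{-2it\sin D}$, the degenerate frequencies are $0$ and $\pi$, and the profile of $u$ is $f(t)=S(-t)u(t)$. Let $\ell^2_s$ have the norm $\|\langle n\rangle^sg\|_{\ell^2}$. Put
\[
\Lambda g=(\hat g(0),\hat g(\pi))\in\C^2,
\]
and let $E\alpha$ be the sequence supported on $\{0,1\}$ with $\Lambda E\alpha=\alpha$. For $|n|<2t$ define $\theta\in(0,\pi)$ and $\varphi$ by $n=2t\cos\theta$ and $\varphi=n\theta-2t\sin\theta+\frac\pi4$. Finally, set
\[
\Theta[W](\xi)=\frac{|W(\xi)|^2+2|W(-\xi)|^2}{4\pi|\sin\xi|}.
\]

We say that $u$ has a \emph{regular profile} if $\|nf(t)\|_{\ell^2}\le t^{o(1)}$ as $t\to\infty$ and there are $\gamma>\frac12$ and $W_0,W_\pi\ge0$ such that
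\begin{equation}\label{regular}
\big||\hat f(t,\xi)|-W_p\big|\les(|\xi-p|+t^{-1/3})^\gamma\qquad(p=0,\pi,\quad t\ge1).
\end{equation}
Condition \eqref{regular} holds whenever $\hat f=e^{i\vartheta(t,\xi)}W(\xi)+O(t^{-\gamma/3})$ with $W\in C^\gamma$, whatever the real phase correction $\vartheta$. Every linear solution with data in $\ell^2_s$, $s>1$, has a regular profile.

\begin{thm}\label{thm1}
Let $s>1$. There are $\e_0,\tau_0,c,c_*>0$ and a Lipschitz map
\[
\Phi:\{h\in\ell^2_s:\Lambda h=0,\ \|h\|_{\ell^2_s}\le\e_0\}\to\C^2,\qquad|\Phi(h)|\les\|h\|_{\ell^2_s}^3,
\]
with the following properties. For $|\alpha|\le\e_0$, let $u^{h,\alpha}$ solve \eqref{eq} with data $h+E(\Phi(h)+\alpha)$.

\emph{(i)} The solution $u=u^{h,0}$ has a regular profile, and $\sup_t t^{1/2}\|u(t)\|_{\ell^\infty}\le C\|h\|_{\ell^2_s}\le c_*/2$. There is a continuous $W$, with $|W(\xi)|\les\|h\|_{\ell^2_s}|\sin\xi|^{1/2+c}$, such that for $t\ge1$, uniformly in $\xi$ and $n$,
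\begin{align}
\hat f(t,\xi)&=W(\xi)e^{-i\Theta[W](\xi)\log t}+O(\|h\|_{\ell^2_s}t^{-c}),\label{asyF}\\
u_n(t)&=1_{|n|<2t}\sum_\pm\frac{W(\pm\theta)}{\sqrt{4\pi t\sin\theta}}e^{\pm i\varphi-i\Theta[W](\pm\theta)\log t}+O(\|h\|_{\ell^2_s}t^{-1/2-c}).\label{asyX}
\end{align}

\emph{(ii)} If $\alpha\neq0$, there is $\alpha^*\in\C^2$ with $|\alpha^*-\alpha|\le|\alpha|/2$ such that
\begin{equation}\label{front}
\|u^{h,\alpha}(t)-u^{h,0}(t)-S(t)E\alpha^*\|_{\ell^\infty}\les|\alpha|t^{-1/3}\big(t^{-c}+|\alpha|^2t^{1/3}\big)
\end{equation}
for $1\le t\le\tau_0|\alpha|^{-6}$. Moreover, $t^{1/2}\|u^{h,\alpha}(t)\|_{\ell^\infty}\ge c_*$ at some time $t\sim|\alpha|^{-6}$.

\emph{(iii)} Let $\alpha\to0$ along a sequence, with $h$ varying arbitrarily, and suppose that the first component of $\alpha^*/|\alpha|$ tends to $\beta$. As a function of $\tau=|\alpha|^6t$ and $y=|\alpha|^2(n-2t)$, the quantity $|\alpha|^{-3}u^{h,\alpha}_n(t)$ converges locally uniformly on $(0,\tau_0]\times\R$ to the solution of \eqref{TNLS} with data $\beta\delta_0$. By this we mean the unique continuous solution satisfying
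\begin{equation}\label{class}
|U-\beta\tau^{-1/3}\operatorname{Ai}(\tau^{-1/3}y)|\les1,\qquad\|(y-\tau\partial_y^2)U\|_{L^2_y}\les\tau^{1/2}.
\end{equation}
\end{thm}

Every sufficiently small datum has the form $h+E(\Phi(h)+\alpha)$. The solutions in (iii) with $\beta\ne0$ differ only by scaling and phase. The symmetry $u_n\mapsto(-1)^nu_{-n}$ gives the corresponding statement at the left front.

Theorem \ref{thm1} leaves open the possibility that solutions with $\alpha\neq0$ return to a scattering regime later. The next two results address this, and neither assumes smallness. The first concerns the norm which Stewart \cite{St} bounds for all small Ablowitz-Ladik solutions.

\begin{thm}\label{thm2}
If $u$ solves \eqref{eq} and $\sup_{t\ge1}\big(\|\hat f\|_{L^\infty}+t^{-1/6}\|nf\|_{\ell^2}\big)<\infty$, then $\Lambda f(t)\to0$ and $t^{1/3}\|u(t)\|_{\ell^\infty}\to0$.
\end{thm}

\begin{thm}\label{thm3}
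The data whose solutions have a regular profile form a meager subset of $\ell^2_s$ for every $s\ge1$, and a meager subset of the Schwartz class $\bigcap_s\ell^2_s$.
\end{thm}

\begin{rmk}
We do not decide whether a generic small solution decays. Part (iii) ties this question to the large time behavior of a single solution of \eqref{TNLS}, and work in fiber optics \cite{WCL} suggests that this solution emits a weakly radiating soliton. We also leave open the critical endpoint $s=1$ of Theorem \ref{thm1}.
\end{rmk}

\subsection{Idea of the proof}

\subsubsection{Step 1: Commuting the weight} We use space-time resonances \cite{GMS,GNT} and normal forms \cite{Sh}. A division lemma lets us commute $n$ through a pseudoproduct of any odd degree. This gives slow growth of $\|nf\|_{\ell^2}$.

\subsubsection{Step 2: Going beyond the critical weight} Since $\|nf\|_{\ell^2}$ is critical, slow growth is not enough. Stronger weights on $f$ are obstructed by a third harmonic. We subtract this harmonic from $nf$ and commute a second time, now through cubic and quintic terms. This gains a fractional weight.

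\subsubsection{Step 3: The degenerate frequencies} The only quantities left uncontrolled are the two components of $\Lambda f$. We select them by a topological shooting argument, a familiar device in the construction of unstable solutions (see, e.g., \cite{CMM}). We estimate differences of solutions in a norm with the scaling used in \cite{St}.

\subsubsection{Step 4: Large solutions} For Theorem \ref{thm3} we place a small bump far ahead of the front. Behind the front, the linearized flow may grow like a large power of $t$. A lattice version of Kato's smoothing effect \cite{K} shows that the perturbation does not reach that region, up to errors of arbitrarily high order. Its zero mode therefore survives, which is incompatible with Theorem \ref{thm2} and \eqref{regular}.

\subsection{Organization of the paper}

Sections \ref{s2} and \ref{s3} contain the multilinear and linear estimates. Section \ref{s4} states the main a priori bound and constructs $\Phi$. The bound and Theorem \ref{thm1}(i) are proved in Sections \ref{s5} and \ref{s6}. Section \ref{s7} gives the Lipschitz estimate and part (ii). Section \ref{s8} proves Theorem \ref{thm2} and part (iii), and Section \ref{s9} proves Theorem \ref{thm3}.

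\section{Preliminaries}\label{s2}

\subsection{Conventions and notation}

Equation \eqref{eq} is an ODE in $\ell^2_s$ which conserves the $\ell^2$ norm. Its solutions are global and depend continuously on the data. For small data, $u(0)\mapsto f(1)$ is analytic and equals the identity up to cubic terms. Unless stated otherwise, $t\ge1$.

We write $\|\cdot\|_p$ for the $\ell^p$ norm and $d=d(\xi)=|\sin\xi|$. Fix a smooth even $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $P_{\le\lambda}=\chi(\sin D/\lambda)$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. Sums over $\lambda$ and $\mu$ are dyadic, and $\lambda_0$ is the least dyadic number $\ge t^{-1/3}$. Distance from the fronts is measured by
\[
\omega_n(t)=\min\big\{1,\big(|2-|n|/t|+t^{-2/3}\big)^{1/2}\big\}.
\]
Note that $\sin\theta\les\omega_n$ and $\omega_{n+m}\les\langle t^{-1/3}m\rangle^{1/2}\omega_n$. The flow $S(t)$ commutes with complex conjugation, and
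\[
L:=S(t)nS(-t)=n-2t\cos D=(n-2t)-t\Delta,
\]
where $\Delta$ is the discrete Laplacian. We use the time-dependent norms
\[
\|g\|_{X_t}=\|g\|_{\ell^2_1}+t^{1/6}|\Lambda g|,\qquad[g]_r=t^{1/2}\|\omega^rS(t)g\|_\infty,\qquad[g]=[g]_0 .
\]
Hardy's inequality gives
\begin{equation}\label{hardy}
\|(d+t^{-1/3})^{-1}\hat g\|_{L^2}\les\|g\|_{X_t}.
\end{equation}

\subsection{Multilinear harmonic analysis}

Let $k\ge3$ be odd and put $\xi=\xi_1+\dots+\xi_k$. For a symbol $m(t,\xi_1,\dots,\xi_k)$ define
\begin{align*}
T_m(u_1,\dots,u_k)_n&=(2\pi)^{-k}\int_{\T^k}e^{in\xi}m\prod\hat u_j(\xi_j),\\
\cT_m(g_1,\dots,g_k)&=t^{(k-1)/2}S(-t)T_m(S(t)g_1,\dots,S(t)g_k).
\end{align*}
The operator $\cT_m$ carries the oscillation $e^{it\phi}$, where $\phi=2\sin\xi-2\sum\sin\xi_j$. Equation \eqref{eq} reads
\begin{equation}\label{prof}
t\partial_tf=\cT_{-i}(f,\bar f,f).
\end{equation}

Let
\[
\rho_0^2=\sum_j\sin^2\xi_j+\sum_{i<j}\sin^2\frac{\xi_i-\xi_j}2,\qquad\rho^2=\rho_0^2+t^{-2/3}.
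\]
Then $\rho_0$ is comparable to the distance from the two \emph{degenerate points} $(0,\dots,0)$ and $(\pi,\dots,\pi)$. We write $m\in\cS^r$ if $|(t\partial_t)^l\partial^\gamma m|\les\rho^{r-|\gamma|}$ for all $l$ and $\gamma$. We say that $m$ has \emph{scale} $\mu$ if:
\begin{itemize}
\item the Fourier coefficients of each $(t\partial_t)^l(\mu\partial)^\gamma m$ are bounded in $\ell^1(\Z^k)$;
\item for some constant $\nu$, we have $t^{-1/3}\les\mu\les\nu\sim\rho$ on the support of $m$;
\item two fixed variables, the \emph{low} ones, satisfy $d(\xi_j)\les\mu$ on the support of $m$.
\end{itemize}
A dyadic partition in $\rho$ writes $m\in\cS^r$ as $\sum\mu^rm_\mu$. Each $m_\mu$ has scale $\mu$ and is supported where $\rho\sim\mu$, so all its variables are low. Only $O(\log2t)$ of these pieces are nonzero before time $t$.

If one cubic piece $m_\mu$ is substituted into an argument of another, $m'_{\mu'}$, the resulting quintic symbol has scale $\min(\mu,\mu')$. Indeed, the $\ell^1$ norms of the Fourier coefficients are submultiplicative, the quintic $\rho$ is comparable to $\max(\mu,\mu')$, and the piece of smaller scale supplies two low variables.

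\begin{lemma}\label{holder}
If $m$ has scale $\mu$ and the $r_j$ are real, then
\begin{equation}\label{wH}
\|\omega^{r_1+\dots+r_k}S(t)\cT_m(g_1,\dots,g_k)\|_2\les\|\omega^{r_1}S(t)g_1\|_2\prod_{j\ge2}[g_j]_{r_j}.
\end{equation}
If $k=3$, then
\begin{equation}\label{CM}
\|\cT_m(g_1,g_2,g_3)\|_2\les\begin{cases}\|g_1\|_2[g_2][g_3],&m\in\cS^0,\\ \|g_1\|_{X_t}[g_2][g_3],&m\in\cS^{-1}.\end{cases}
\end{equation}
The arguments may be permuted in both estimates.
\end{lemma}

\begin{proof}
Expand $m$ in a Fourier series, so that $T_m$ is a sum of products of translates. The coefficients are summable against any power of $\langle\mu\vec n\rangle$, and $\omega$ varies slowly at the scale $t^{1/3}\gtrsim\mu^{-1}$. This proves \eqref{wH}.

The Coifman-Meyer theorem \cite{CM,MS} states that a symbol on $\R^3$ with $|\partial^\gamma m|\les|\vec\xi|^{-|\gamma|}$ maps $L^2\times L^\infty\times L^\infty$ to $L^2$. For the part of $m\in\cS^0$ supported in $|\xi_j|\le\frac12$, cut the inputs off smoothly to $|\xi_j|\le1$ and regard them as band-limited functions on $\R$. Their $L^2$ and $L^\infty$ norms are controlled by the discrete ones. The output has spectrum in $(-\pi,\pi)$, so its $\ell^2$ and $L^2$ norms agree. Multiplication by $(-1)^n$ handles the other degenerate point, and the rest of $m$ is uniformly smooth. For $m\in\cS^{-1}$, apply this to $m\cdot(\sin\xi_1+it^{-1/3})\in\cS^0$ and use \eqref{hardy}.
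\end{proof}

\subsection{Commuting the weight}

\begin{lemma}\label{division}
For each odd $k\ge3$ there are $q_1,\dots,q_k\in\cS^0$ with sum $1$, and $q_0,q_*\in\cS^{-1}$, such that
\[
2t\cos\xi-\sum_{j=1}^k2tq_j\cos\xi_j=t\phi q_0+q_* .
\]
If $k=3$, then $q_0$ is supported where $|\xi_i-\xi_j|\le d(\xi_1)/100$ for all $i,j$ and $\rho\sim d(\xi_1)$.
\end{lemma}

\begin{proof}
Put $F=2\cos\xi-2\cos\xi_1$ and $F_j=2\cos\xi_j-2\cos\xi_1$. We first solve
\begin{equation}\label{div}
F=\tilde q_0\phi+\sum_{j\ge2}\tilde q_jF_j
\end{equation}
smoothly near a point where $\rho_0>0$. If some $F_j\ne0$, divide by it. Otherwise $\xi_j=\pm\xi_1$ for all $j$, with $\sin\xi_1\neq0$, and $\xi=l\xi_1$ for an odd integer $l$. If $|l|\ge3$, then $\phi=2(\sin l\xi_1-l\sin\xi_1)\neq0$, and we divide by $\phi$. If $|l|=1$, then $(\xi_1,F_2,\dots,F_k)$ are local coordinates and $F$ vanishes on $\{F_2=\dots=F_k=0\}$. Taylor's formula then gives \eqref{div} with $\tilde q_0=0$.

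Near the origin write $\vec\xi=r\vec\zeta$ with $|\vec\zeta|=1$. The functions $F/r^2$, $F_j/r^2$ and $\phi/r^3$ are smooth in $(r,\vec\zeta)$ up to $r=0$. At $r=0$ we have $F_j/r^2=\zeta_1^2-\zeta_j^2$. At a common zero of these functions $\zeta_j=\pm k^{-1/2}$, and they form local coordinates together with $r$. If $l$ is the sum of the signs, then $\phi/r^3=-\frac13(l^3-l)k^{-3/2}$ there. If $|l|=1$, then $F$ vanishes on the corresponding ray. Thus the same three cases apply. The other degenerate point is treated identically, since translating every $\xi_j$ by $\pi$ changes the signs of $F$, $F_j$ and $\phi$.

A finite partition of unity now gives \eqref{div} with $|\partial^\gamma\tilde q_j|\les\rho_0^{-|\gamma|}$ for $j\ge2$ and $|\partial^\gamma\tilde q_0|\les\rho_0^{-1-|\gamma|}$. The coefficient $\tilde q_0$ is supported in as small a conic neighborhood of the curves $|l|\ge3$ as we wish. With $\chi_t=\chi(t^{1/3}\rho_0)$, take $q_j=(1-\chi_t)\tilde q_j$ for $j\ne1$, $q_1=1-\sum_{j\ge2}q_j$ and $q_*=t\chi_tF$.
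\end{proof}

\begin{lemma}\label{commute}
With $m''=iq_0m$ and a suitable $m'$,
\begin{equation}\label{comm}
\begin{split}
n\cT_m(\vec g)={}&t\partial_t\big(\cT_{m''}(\vec g)\big)+\cT_{m'}(\vec g)\\
&+\sum_j\big(\cT_{q_jm}(\dots,ng_j,\dots)-\cT_{m''}(\dots,t\partial_tg_j,\dots)\big).
\end{split}
\end{equation}
If $m\in\cS^0$, then $m',m''\in\cS^{-1}$. If $m$ has scale $\mu$, so do $q_jm$, $\mu m'$ and $\mu m''$.
\end{lemma}

\begin{proof}
For each $j$ we have $nT_m=T_m(\dots,nu_j,\dots)+T_{i\partial_jm}$. Apply this to each term of $m=\sum q_jm$. Lemma \ref{division} gives
\[
LT_m=\sum_jT_{q_jm}(\dots,Lu_j,\dots)+T_{i\sum\partial_j(q_jm)-q_*m}+T_{it\phi m''}.
\]
The factor $it\phi$ arises when $t\partial_t$ falls on $e^{it\phi}$. Hence \eqref{comm} holds with $m'=i\sum\partial_j(q_jm)-q_*m-(t\partial_t+\frac{k-1}2)m''$. For the last assertion, localize the $q$'s to $\rho\sim\nu$ and use $\nu\gtrsim\mu$.
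\end{proof}

We always use \eqref{comm} after integrating against $dt/t$. Thus, to estimate its first term, it suffices to estimate the boundary term $\cT_{m''}(\vec g)$.

\section{Linear estimates}\label{s3}

Let $\|g\|_B=\sum_RR^{1/2}\|g\|_{\ell^2(R\le\langle n\rangle<2R)}$, summed over dyadic $R\ge1$. Then
\[
\|g\|_1\les\|g\|_B\les\|g\|_2^{1/2}\|g\|_{\ell^2_1}^{1/2}.
\]
Put $e(\lambda)=\|\partial_\xi\hat g\|_{L^2(d\le2\lambda)}+t^{1/6}|\Lambda g|$.

\begin{lemma}
We have
\begin{gather}
[g]_{1/2}\les\|g\|_B,\qquad[(1-P_{\le\lambda})g]\les\lambda^{-1/2}\|g\|_1,\label{L1}\\
[P_{\le\lambda_0}g]\les e(\lambda_0),\qquad[g]\les\|g\|_{X_t}.\label{L2}
\end{gather}
For $\lambda_0\le\lambda\le1$,
\begin{equation}\label{L3}
(S(t)P_\lambda g)_n=1_{|n|<2t}\sum_\pm\frac{\widehat{P_\lambda g}(\pm\theta)}{\sqrt{4\pi t\sin\theta}}e^{\pm i\varphi}+O\big(t^{-1/2}(t\lambda^3)^{-1/4}e(\lambda)\big).
\end{equation}
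If $g$ depends on time, $t\le t'\le2t$ and $0\le r\le1$, then
\begin{equation}\label{L4}
t^{1/6}|\Lambda g(t')-\Lambda g(t)|\les\|\partial_\xi(\hat g(t')-\hat g(t))\|_{L^2(d\le t^{-1/3})}+t^{-r/3}\sup_{t\le\tau\le t'}[\tau\partial_\tau g]_{-r}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=n\xi-2t\sin\xi$, so that $|\psi''|=2td$. Van der Corput's lemma gives the second bound in \eqref{L1}. Applied separately on $d\ll\omega_n$ and $d\gtrsim\omega_n$, it also bounds the kernel of $S(t)$ by $(t\omega_n)^{-1/2}$. Since $\sum_{|m|\le R}\omega_{n-m}^{-1}\les R\omega_n^{-1}$, the first bound follows from Cauchy-Schwarz.

For $\lambda\ge\lambda_0$ we have $|\hat g|\les\lambda^{1/2}e(\lambda)$ on $d\le2\lambda$. This gives the first bound in \eqref{L2}. It also shows that $H=\widehat{P_\lambda g}$ satisfies $\|H'\|_{L^2}\les e(\lambda)$. If $|n|\ge2t$ or $\sin\theta\notin[\lambda/4,4\lambda]$, then $|\psi'|\gtrsim t\lambda^2$ on the support of $H$, and one integration by parts gives \eqref{L3}. Otherwise, this argument applies except on the components $I_\pm$ of $\{\lambda/8\le d\le8\lambda\}$ containing $\pm\theta$. There
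\[
\int_{I_\pm}He^{i\psi}=H(\pm\theta)\int_{I_\pm}e^{i\psi}+\int_{I_\pm}H'K,
\]
where $K(\xi)$ is, up to sign, the integral of $e^{i\psi}$ from $\xi$ to the endpoint on the same side of $\pm\theta$. Van der Corput's lemma gives $|K|\les\min\{(t\lambda)^{-1/2},(t\lambda|\xi\mp\theta|)^{-1}\}$, so $\|K\|_{L^2}\les(t\lambda)^{-3/4}$. Stationary phase evaluates $\int_{I_\pm}e^{i\psi}$ with error $O((t\lambda^2)^{-1})$. This proves \eqref{L3}. For each $n$ only $O(1)$ values of $\lambda$ have a nonzero main term, so summation completes \eqref{L2}.

For \eqref{L4}, replace $\hat g(0)$ and $\hat g(\pi)$ by smooth averages over intervals of length $t^{-1/3}$. The error is bounded by the first term on the right. For $\tau\sim t$, such an average of $\hat g$ equals $\sum K_n(S(\tau)g)_n$, where
\begin{equation}\label{avg}
|K_n|\les\langle t^{-1/3}(|n|-2\tau)\rangle^{-10}.
\end{equation}
Apply this to $\partial_\tau g$ and integrate in $\tau$.
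\end{proof}

\section{Bootstrap and construction of the manifold}\label{s4}

\subsection{The a priori estimate}

Fix
\[
\kappa=\min(s-1,\tfrac1{10}),\qquad\sigma=\tfrac34\kappa,\qquad\delta=\eta\kappa/1000,
\]
where $\eta\le\frac1{100}$ is an absolute constant chosen in Section \ref{s6}. We call a solution \emph{trapped} on $[1,T]$ if
\begin{equation}\label{trap}
\|u(0)\|_{\ell^2_s}\le\e,\qquad|\Lambda f(t)|\le\e t^{-1/6-\sigma/3}\quad(1\le t\le T).
\end{equation}

\begin{prop}\label{apriori}
There is $M$ such that the following holds for small $\e$, with $\e_1=M\e$. A solution trapped on $[1,T]$ satisfies there, for all dyadic $\mu\le1$,
\begin{equation}\label{boot}
\begin{gathered}
\|f\|_{X_t}\le\e_1t^\delta,\qquad|\hat f|\le\e_1(d+t^{-1/3})^{1/2+\sigma},\\
|(P_{\le\mu}u)_n|\le\e_1t^{-1/2}\min(\mu+t^{-1/3},\omega_n)^\sigma .
\end{gathered}
\end{equation}
Moreover,
\begin{gather}
\|\omega^{-\sigma}Lu\|_2\les\e t^{4\delta},\label{local}\\
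|\Lambda f(t')-\Lambda f(t)|\le C_1\e^3t^{-1/6-\sigma/3}\qquad(t\le t'\le\min(2t,T)).\label{drift}
\end{gather}
\end{prop}

If $M$ is large, \eqref{boot} holds with room to spare at $t=1$. In Sections \ref{s5} and \ref{s6} we assume \eqref{boot} on an interval and recover it with $C\e$ in place of $\e_1$. Here $C$ is independent of $M$, provided $\e$ is small in terms of $M$. The proposition then follows by continuity.

We record some immediate consequences of \eqref{boot}. For $\mu\gtrsim t^{-1/3}$,
\begin{equation}\label{basic}
\mu^{-1}\|P_{\le\mu}f\|_2+[P_{\le\mu}f]\les\e_1\mu^\sigma,\qquad[f]_{-\sigma}\le\e_1,\qquad[t\partial_tf]_{-3\sigma}\le\e_1^3 .
\end{equation}

\subsection{The shooting argument}

Assume Proposition \ref{apriori}. Let $\Lambda h=0$ and $\e=2\|h\|_{\ell^2_s}$. For the solution with data $h+E\zeta$, where $|\zeta|\ll\e$, put $A_j(\zeta)=\Lambda f(2^j)$. Let $r_j=2^{-j(1/6+\sigma/3)}$, and let $\pi_j$ be the radial retraction of $\C^2$ onto the ball of radius $C_1\e^3r_j$. The map
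\[
\Gamma(\zeta)=A_0+\sum_{j\ge0}\pi_j(A_{j+1}-A_j)
\]
is continuous, and $\Gamma(\zeta)=\zeta+O(\e^3)$. By Brouwer's theorem it has a zero $\zeta=\Phi(h)=O(\e^3)$.

The corresponding solution satisfies \eqref{trap} with $T=1$. Suppose it is trapped on $[1,2^j]$. By \eqref{drift}, the first $j$ retractions act trivially, so $\Gamma=0$ gives $|A_j|\les\e^3r_j$. By \eqref{drift} again, $|\Lambda f(t)|\les\e^3r_j$ on $[2^j,2^{j+1}]$ for as long as the solution is trapped. This improves \eqref{trap}, so the solution is trapped on $[1,2^{j+1}]$. Hence $u^{h,0}$ is trapped for all time.

\section{The weighted estimates}\label{s5}

\subsection{The first weight}

Let $b=\cT_{q_0}(f,\bar f,f)$ and $z=nf-b$. From now on we omit complex conjugates on arguments, since they do not affect the estimates. By \eqref{prof} and \eqref{comm},
\begin{equation}\label{zeq}
t\partial_tz=\sum_j\cT_{-iq_j}(\dots,nf,\dots)+\cT_{m'}(f,f,f)-\sum_j\cT_{q_0}(\dots,t\partial_tf,\dots)
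\end{equation}
with $m'\in\cS^{-1}$. By \eqref{wH} and \eqref{basic}, the dyadic pieces of $b$ satisfy
\begin{equation}\label{bmu}
\|b_\mu\|_2\les\e_1^3\mu^{3\sigma},\qquad\|\omega^{-\sigma}S(t)b_\mu\|_2\les\e_1^3\mu^\sigma .
\end{equation}
By \eqref{CM}, $\|t\partial_tz\|_2\les\e_1^3t^\delta$. Integrating and using \eqref{trap}, we find
\begin{equation}\label{first}
\|z\|_2+\|f\|_{X_t}\les\e t^\delta .
\end{equation}
This improves the first bound in \eqref{boot}.

\subsection{The fractional gain}

Define
\[
\|y\|_Y=\|y\|_2+\sup_{R\ge1}R^\kappa\|\min(1,|n|/R)y\|_2\les\|y\|_{\ell^2_\kappa}.
\]
The quantity $N(t)=\|z(t)\|_Y$ is locally bounded, and $\|z(1)-nf(0)\|_Y\les\e^3$. We claim that
\begin{equation}\label{Yest}
\|z(t)-z(1)\|_Y\les\e_1^3t^{4\delta}+\e_1^2\int_1^tN(\tau)\frac{d\tau}\tau .
\end{equation}

Substitute $nf=z+b$ and \eqref{prof} into \eqref{zeq}, and decompose every cubic symbol dyadically. We obtain
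\begin{itemize}
\item $O(\log2t)$ \emph{linear terms} $\cT_m(z,f,f)$, up to the order of the arguments, where $m$ has scale $\mu$ and all variables are low, with $O(1)$ terms for each $\mu$;
\item $O(\log^22t)$ \emph{source terms} $\mu^{-1}\cT_m(f,\dots,f)$ of degree three or five, where $m$ has scale $\mu$.
\end{itemize}
Fix $R\ge1$. For each contribution to $z(t)-z(1)$ we may estimate either its $\ell^2$ norm or $R^{-1}$ times its norm with weight $n$. Put $\mu_R=R^{-1/(1+2\sigma)}$. Then
\[
\mu_R^{2\sigma}=(R\mu_R)^{-1}\le R^{-\kappa}.
\]

\subsubsection{Terms with $\mu\le\mu_R$} In a source term, put one low factor in $\ell^2$ and the other factors in $\ell^\infty$. In a linear term, put $z$ in $\ell^2$. By \eqref{basic}, each term has norm $\les\e_1^3t^\delta\mu^{2\sigma}\le\e_1^3t^\delta R^{-\kappa}$. This is acceptable after summation and integration.

\subsubsection{Source terms with $\mu>\mu_R$} Apply \eqref{comm}. If $n$ falls on a factor, put that factor in $\ell^2$. Every other term has an additional $\mu^{-1}$ and at most one differentiated factor. It therefore has an undifferentiated low factor, which we put in $\ell^2$ to absorb this $\mu^{-1}$. All terms are $O(\mu^{-1}\e_1^3t^\delta)$. This is acceptable because $(R\mu)^{-1}\le R^{-\kappa}$.

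\subsubsection{Linear terms with $\mu>\mu_R$} Let $y=1_{|n|\le R}z$, $z^\sharp=(1-P_{\le1/R})y$ and $z^\flat=z-z^\sharp$. The definition of $Y$ gives
\[
\|y\|_B\les\min\big\{R^{1/2-\kappa}N,\ R^{1/2-\kappa/2}(N\|z\|_2)^{1/2}\big\}.
\]
Also $|(P_{\le1/R}y)_n|\les R^{-1}\langle n/R\rangle^{-10}\|y\|_1$. Hence
\[
\|z^\flat\|_2+R^{-1}\|nz^\sharp\|_2\les R^{-\kappa}N,\qquad\|z^\sharp\|_B\les\|y\|_B .
\]
Interpolating between the two bounds in \eqref{L1}, we get $[z^\sharp]_\sigma\les R^{1/2-\sigma}\|y\|_B$.

The term $\cT_m(z^\flat,f,f)$ has norm $\les\e_1^2\mu^{2\sigma}R^{-\kappa}N$, which is summable in $\mu$. To $\cT_m(z^\sharp,f,f)$ we apply \eqref{comm} and divide by $R$. If $n$ falls on $z^\sharp$, we obtain the same summable bound. In the terms with $m'$ or $m''$, we put $z^\sharp$ or $t\partial_tz^\sharp$ in $\ell^2$ and obtain $(R\mu)^{-1}\e_1^3t^\delta$. If $n$ falls on $f$, we use \eqref{wH}. After summing in $\mu$, these last terms are bounded by
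\begin{align*}
R^{-1}\log(2t)\|nf\|_2[f]_{-\sigma}[z^\sharp]_\sigma&\les R^{-\sigma-\kappa/2}\e_1^2\log(2t)\,t^\delta(N\e_1t^\delta)^{1/2}\\
&\les R^{-\kappa}\e_1^2(N+\e_1t^{4\delta}).
\end{align*}
This proves \eqref{Yest}. Since $\e_1^2\ll\delta$, Gr\"onwall's inequality yields
\begin{equation}\label{Ybound}
N(t)\les\e t^{4\delta},\qquad\|z(t)-nf(0)\|_Y\les\e_1^3t^{4\delta}.
\end{equation}

\subsection{Decay at the degenerate frequencies}

For any $y\in Y$ and $\lambda\le1$,
\begin{equation}\label{Yloc}
\|\hat y\|_{L^2(d\le\lambda)}+\|S(t)y\|_{\ell^2(\omega\le\lambda)}\les\lambda^\kappa\|y\|_Y .
\end{equation}
To see this, split $y$ at $|n|=1/\lambda$. The outer part has $\ell^2$ norm $\les\lambda^\kappa\|y\|_Y$. The inner part has $B$ norm $\les\lambda^{\kappa-1/2}\|y\|_Y$. For this part, bound $\hat y$ by the $\ell^1$ norm, and use \eqref{L1} together with $\sum_{\omega_n\le\lambda}(t\omega_n)^{-1}\les\lambda$, valid for $\lambda\le\frac12$.

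Estimate \eqref{local} follows from \eqref{bmu}, \eqref{Ybound} and \eqref{Yloc}.

We also need to localize $b$ in frequency. For $\mu\ll1$, the support property of $q_0$ shows that $\hat b_\mu$ is supported where $d\sim\mu$, and we use \eqref{bmu}. For $\mu\sim1$, consider the Hessian of $\phi$ in $(\xi_1,\xi_2)$ at fixed $\xi$:
\begin{equation}\label{hess}
2\begin{pmatrix}\sin\xi_1+\sin\xi_3&\sin\xi_3\\ \sin\xi_3&\sin\xi_2+\sin\xi_3\end{pmatrix}.
\end{equation}
It is uniformly definite on the support of the symbol. Expand each $\hat f$ in its Fourier series. This adds linear functions to the phase, and each resulting integral is $O(t^{-1})$ uniformly. Thus $|\hat b_\mu|\les\|f\|_1^3\les\e_1^3t^{3\delta}$. Since $\kappa\le\min(3\sigma,\frac12)$, we conclude that
\begin{equation}\label{lowfreq}
\|\partial_\xi(\hat f(t)-\hat f(0))\|_{L^2(d\le\lambda)}\les\e_1^3\lambda^\kappa t^{4\delta}.
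\end{equation}

Now \eqref{L4} with $r=3\sigma$ gives \eqref{drift}. For $g=f$, estimates \eqref{trap} and \eqref{lowfreq} give $e(\lambda)\les\e(\lambda^\kappa t^{4\delta}+t^{-\sigma/3})$. Since $4\delta\le\eta(\kappa-\sigma)$, it follows that
\begin{gather}
\sum_{\lambda_0\le\lambda\le1}(t\lambda^3)^{-1/4}e(\lambda)\les\e t^{-\sigma/3},\label{errsum}\\
|\hat f|\les\e(d+t^{-1/3})^{1/2+\sigma}\qquad\text{if }d\le t^{-\eta}.\label{near}
\end{gather}

\section{The stationary phase estimate}\label{s6}

\subsection{The asymptotic equation}

Because of \eqref{near}, we can afford to lose fixed powers of $d=d(\xi)$.

\begin{lemma}
For $d>0$ and an absolute constant $C$,
\begin{equation}\label{ode}
\begin{split}
t\partial_t\hat f(\xi)={}&-i\Theta[\hat f]\hat f(\xi)+\sum_{3\zeta=\xi}a(\zeta)e^{-8it\sin^3\zeta}\hat f(\zeta)^2\overline{\hat f(-\zeta)}\\
&+O\big(d^{-C}t^{-1/10}\|f\|_{\ell^2_1}^3\big).
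\end{split}
\end{equation}
The sum has three terms, in which $d(\zeta)\ge d/3$ and $|a(\zeta)|\les d^{-1}$.
\end{lemma}

\begin{proof}
We have
\[
t\partial_t\hat f(\xi)=-\frac{it}{4\pi^2}\iint e^{it\phi}\hat f(\xi_1)\overline{\hat f(-\xi_2)}\hat f(\xi_3)\,d\xi_1d\xi_2 .
\]
The phase is stationary when all the $\cos\xi_j$ agree. This happens at the three permutations of $(\xi,\xi,-\xi)$, where $\phi=0$, and at the three points $(\zeta,\zeta,\zeta)$, where $\phi=-8\sin^3\zeta$. These points are at distance $\gtrsim d$ from each other, and at each of them the inverse of \eqref{hess} is $O(d^{-1})$. Cut off smoothly to discs about them, of radius a small multiple of $d$.

Since $|\cos\xi_i-\cos\xi_j|\le r^2$ implies $\xi_i=\pm\xi_j+O(r)$, we have $|\nabla\phi|\gtrsim d^2$ on the support of the remainder. Integrate by parts once there. This produces Fourier transforms of pseudoproducts of $u,u$ and either $u$ or $Lu$, whose symbols have Fourier coefficients of $\ell^1$ norm $O(d^{-C})$. Estimating these pseudoproducts in $\ell^1$ gives $d^{-C}\|f\|_{\ell^2_1}^2\|u\|_\infty\les d^{-C}t^{-1/3}\|f\|_{\ell^2_1}^3$.

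On the discs, expand the three factors in Fourier series. The integral with amplitude $e^{-i\vec n\cdot\vec\xi}$ is $O(d^{-C}t^{-1})$ uniformly in $\vec n$, because the Hessian is nondegenerate. It differs from its leading stationary phase term by $O(d^{-C}t^{-2}\langle\vec n\rangle^4)$. The error is therefore $O(d^{-C}t^{-11/10}\langle\vec n\rangle^{2/5})$, and $\sum\langle n\rangle^{2/5}|f_n|\les\|f\|_{\ell^2_1}$.

At the first three points the Hessian has determinant $-4\sin^2\xi$. Each contributes with the coefficient $-i/(4\pi d)$, and their sum is $-i\Theta[\hat f]\hat f$.
\end{proof}

\subsection{Closing the bootstrap}

Let $t_\xi=d^{-1/\eta}$ and $\vartheta=\int_{t_\xi}^t\Theta[\hat f(\tau)]\,d\tau/\tau$. Multiply \eqref{ode} by $e^{i\vartheta}/t$ and integrate. In the oscillating terms, integrate by parts in time, using \eqref{ode} again to bound $\partial_t\hat f(\pm\zeta)$. For $t_\xi\le t\le t'$ we obtain
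\begin{equation}\label{cauchy}
\big|(e^{i\vartheta}\hat f)(t')-(e^{i\vartheta}\hat f)(t)\big|\les\e_1^3d^{-C'}t^{-1/10+5\delta}\le\e_1^3d\,t^{-1/20},
\end{equation}
where $C'$ is absolute and $\eta$ is chosen so that $(C'+1)\eta\le\frac1{40}$.

Together with \eqref{near} at time $t_\xi$, this gives $|\hat f|\les\e(d+t^{-1/3})^{1/2+\sigma}$ at every frequency. Now sum \eqref{L3} over $\lambda_0<\lambda\le\mu$, and use \eqref{L2} and \eqref{errsum}. The main term vanishes unless $t^{-1/3}\les\sin\theta\les\min(\mu,\omega_n)$. We obtain the last bound in \eqref{boot} with constant $C\e$. For $\mu<\lambda_0$ that bound follows directly from the bound on $\hat f$. This proves Proposition \ref{apriori}.

\subsection{Verifying the asymptotics}

Let $u$ be trapped for all time. By \eqref{cauchy}, $\Theta[\hat f(t)](\xi)$ converges at the rate $t^{-1/20}$ for $t\ge t_\xi$. Hence there is $W$, with $|W|\les\e d^{1/2+\sigma}$, such that $\hat f-We^{-i\Theta[W]\log t}=O(\e t^{-1/20})$ for $d\ge t^{-\eta}$. For smaller $d$ both terms are $O(\e t^{-\eta/2})$. This proves \eqref{asyF}. Uniform convergence shows that $|W|$, $\Theta[W]$ and $W$ are continuous.

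Let $F(t)$ be the Fourier transform of $(1-P_{\le\lambda_0})f(t)$. Then
\[
|F|\les\e d^{1/2+\sigma},\qquad|F-We^{-i\Theta[W]\log t}|\les\e\min(d^{1/2+\sigma},t^{-\eta/2})\les\e d^{1/2}t^{-c}.
\]
Summing \eqref{L3} and using \eqref{errsum} gives \eqref{asyX}.

It remains to check that the profile is regular. Condition \eqref{regular} holds with $W_0=W_\pi=0$. Let $\mathcal E(t)=1+\|nf(t)\|_2$, and for $t\ge4$ put
\[
H=F(\sqrt t)\exp\big(-i\Theta[F(\sqrt t)]\log\sqrt t\big).
\]
The bounds on $F$ give $\|H\|_{H^1}\les\mathcal E(\sqrt t)\log t$ and $\|\hat f(t)-H\|_{L^\infty}\les t^{-\eta/4}\log t$. With $R=t^{4\delta/\kappa}$, these control $nf$ on $|n|\le R$. On $|n|>R$ we have $nf=z+b=O(1)$ in $\ell^2$, by \eqref{bmu} and \eqref{Ybound}. Thus $\mathcal E(t)\les\mathcal E(\sqrt t)\log t$. Iterating, $\mathcal E(t)\les\exp(C(\log\log t)^2)$. This proves Theorem \ref{thm1}(i), with $c_*$ to be fixed in the next section.

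\section{Solutions off the manifold}\label{s7}

\subsection{The difference estimate}

\begin{prop}\label{diff}
There is $c_0>0$ such that the following holds for small $\e$. Let $u$ be trapped for all time, and let $u+w$ be another solution. Put $g=S(-t)w$, $a=\|w(0)\|_{\ell^2_1}$ and $G(t)=at^{1/6}$. If $1\le t\le t'$ and $G(t')\le c_0$, then
\begin{equation}\label{diffest}
\|g(t)\|_{\ell^2_1}\les G(t)\big(t^{-\sigma/10}+G(t)^2\big),\qquad|\Lambda g(t')-\Lambda g(t)|\les a\big(\e t^{-\sigma/10}+G(t')^2\big).
\end{equation}
\end{prop}

\begin{proof}
Assume that $\|g\|_{X_t}\le M'G$ on an interval, where $M'$ is large and $M'c_0\le1$. We write $\les'$ when the constant depends on $M'$. By \eqref{L2}, $[g]\les M'G$. The $\ell^2$ energy estimate for $w$ then gives $\|g\|_2\les at^\delta$, so $[g]_{1/2}\les'Gt^{-1/12+\delta}$ by \eqref{L1}. We also have the pointwise bound $|S(t)t\partial_tg|\les|w|$. By interpolation,
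\begin{equation}\label{gain}
[g]_\sigma+[t\partial_tg]_\sigma\les'Gt^{-\sigma/7}.
\end{equation}

The derivative $t\partial_tg$ is a sum of terms $\cT_{-i}$ whose arguments are $f$ or $g$, with at least one $g$. Apply \eqref{comm} to each of them. If all three arguments are $g$, every resulting term is $\les'G^3$ by \eqref{CM}. Otherwise there are three kinds of terms.

(a) \emph{The weight falls on $g$.} By \eqref{CM}, the term is $\les\e\|ng\|_2$.

(b) \emph{The weight falls on $f$.} Decompose dyadically. By \eqref{wH}, \eqref{local} and \eqref{gain}, the term is
\[
\les\log(2t)\|\omega^{-\sigma}Lu\|_2[g]_\sigma\les'\e Gt^{-\sigma/10}.
\]

(c) \emph{The symbol is in $\cS^{-1}$.} Two of the arguments are of the same type, $f$ or $g$, and one of these two is undifferentiated. Decompose dyadically and put that argument in $\ell^2$, absorbing $\mu^{-1}$ by \eqref{hardy}. One argument of each type remains, and we estimate them in $[\,\cdot\,]_{-\sigma}$ and $[\,\cdot\,]_\sigma$. The term is again $\les'\e Gt^{-\sigma/10}$.

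Gr\"onwall's inequality gives
\[
\|g\|_{\ell^2_1}\le Cat^{1/12}+C_{M'}(\e Gt^{-\sigma/10}+G^3).
\]
Inserting this in (a), we find $\|n(g(t')-g(t))\|_2\les'\e Gt^{-\sigma/10}+G^3$ for $t\le t'\le2t$. Moreover, $|S(t)t\partial_tg|\les'(\e^2\omega^{2\sigma}+G^2)|w|$. Thus \eqref{L4} with $r=2\sigma$ gives the second bound in \eqref{diffest} for $t'\le2t$, and summation gives it in general. Since $\|g(1)\|_{X_1}\les a$, the bootstrap closes if we first take $M'$ large and then $c_0$ and $\e$ small.
\end{proof}

\subsection{The Lipschitz bound}

Suppose that both solutions are trapped for all time, with $\e=2\e_0$. Then $a\le2\e$, so there is $t_*\ge1$ with $G(t_*)=\e^{1/3}$. By \eqref{trap}, $|\Lambda g(t_*)|\le2\e t_*^{-1/6}=2\e^{2/3}a$. By \eqref{diffest} and the local theory on $[0,1]$, $|\Lambda g(t_*)-\Lambda g(0)|\les\e^{2/3}a$. Therefore
\[
|\Phi(h)-\Phi(h')|\les\e^{2/3}\big(\|h-h'\|_{\ell^2_1}+|\Phi(h)-\Phi(h')|\big).
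\]
This shows that $\Phi$ is uniquely determined and Lipschitz.

\subsection{Proof of Theorem \ref{thm1}(ii)}

Apply Proposition \ref{diff} with $u=u^{h,0}$ and $w(0)=E\alpha$, so that $a\sim|\alpha|$. The condition $G\le c_0$ holds for $t\le\tau_0|\alpha|^{-6}$ if $\tau_0$ is small. Define $t_0$ by $t_0^{-\sigma/10}=G(t_0)^2$ and put $\alpha^*=\Lambda g(t_0)$. For small $\e_0$ the time $t_0$ lies in this range, and $|\alpha^*-\alpha|\le|\alpha|/2$. By \eqref{diffest},
\[
\|g(t)-E\alpha^*\|_{X_t}\les G(t^{-\sigma/10}+G^2),
\]
and \eqref{front} follows from \eqref{L2}.

The kernel of $S(t)$ is $J_n(2t)$, which equals $t^{-1/3}\big(\operatorname{Ai}(t^{-1/3}(n-2t))+o(1)\big)$ when $n-2t=O(t^{1/3})$. Using both fronts, we get $\|S(t)E\alpha^*\|_\infty\gtrsim|\alpha|t^{-1/3}$ for large $t$. Take $t=\tau_1|\alpha|^{-6}$ with $\tau_1$ small and fixed. Then \eqref{front} gives $t^{1/2}\|w\|_\infty\ge2c_*$, where $c_*\sim\tau_1^{1/6}$ is independent of $\e_0$. Decrease $\e_0$ until $t^{1/2}\|u^{h,0}\|_\infty\le c_*/2$ for all $t$. This completes the proof. \qed

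\section{Behavior at the fronts}\label{s8}

Both proofs in this section use the same compactness argument. Suppose that $\|g\|_{X_t}\les at^{1/6}$ and $w=S(t)g$. Then $|w|\les at^{-1/3}$. Since $t\Delta w=(n-2t)w-Lw$, the $\ell^2$ norm of $\Delta w$ on $|n-2t|\le At^{1/3}$ is $O_A(at^{-5/6})$. Hence
\begin{equation}\label{lip}
|w_{n+1}-w_n|\les_Aat^{-2/3}\qquad\text{for }|n-2t|\le At^{1/3}.
\end{equation}
Thus the rescaled fronts below, interpolated linearly in $y$, are locally bounded and locally Lipschitz in $y$. Next, let $y=r(n-2t)$ with $r$ constant, and let $\psi\in C_c^\infty$. Summation by parts in \eqref{eq} gives
\begin{equation}\label{weak}
\frac d{dt}\sum_n\psi(y)u_n=\sum_{|y|\les1}\Big(\frac{r^3}3\psi'''(y)+O(r^5)\Big)u_n-i\sum_n\psi(y)|u_n|^2u_n .
\end{equation}
This yields weak equicontinuity in the rescaled time. Together with \eqref{lip}, it gives locally uniform convergence along a subsequence, and it identifies the limit equation.

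\subsection{Proof of Theorem \ref{thm2}}

Let $t_k\to\infty$ and put
\[
V_k(\tau,y)=t_k^{1/3}u_n(t),\qquad t=t_k+t_k^{2/3}\tau,\quad y=t_k^{-1/3}(n-2t).
\]
On this time scale the first sum in \eqref{weak} contributes $O(t_k^{-1/3})$. Any limit $V$ therefore solves $\partial_\tau V=-i|V|^2V$ for all $\tau\in\R$, so $V=V_0e^{-i|V_0|^2\tau}$. The bound on $Lu$ gives $(y-\partial_y^2)V_0\in L^2(\R)$.

By \eqref{lip}, the local Lipschitz constants of $V$ in $y$ are independent of $\tau$. This forces $|V_0|$ to be constant. Then
\[
\Re\big(\bar V_0(y-\partial_y^2)V_0\big)=y|V_0|^2+|V_0'|^2,
\]
so $|(y-\partial_y^2)V_0|\ge y|V_0|$ for $y>0$. Hence $V_0=0$. By symmetry, $t^{1/3}u_n(t)\to0$ uniformly on $||n|-2t|\le At^{1/3}$, for every $A$.

By \eqref{avg}, the functions $\zeta\mapsto\hat f(t,p+t^{-1/3}\zeta)$, $p=0,\pi$, tend to zero as distributions. They are bounded in $C^{1/2}$, so they tend to zero locally uniformly. Thus $\Lambda f\to0$, and $\|P_{\le A\lambda_0}u\|_\infty=o(t^{-1/3})$ for each fixed dyadic $A$. By \eqref{L3}, the other frequencies contribute $O(A^{-1/2}t^{-1/3})$. \qed

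\subsection{Proof of Theorem \ref{thm1}(iii)}

By \eqref{boot}, $|\alpha|^{-3}|u^{h,0}|\les\tau^{-1/2}\omega^\sigma$, which tends to zero on compact sets of $(\tau,y)$. Apply \eqref{lip} to $w=u^{h,\alpha}-u^{h,0}$, and apply \eqref{weak} to both solutions with $r=|\alpha|^2$. We find that $|\alpha|^{-3}u^{h,\alpha}$ has locally uniform subsequential limits, and that they solve \eqref{TNLS}. By \eqref{front} and \eqref{diffest}, they satisfy \eqref{class}.

It remains to prove uniqueness, for which we use Kato's exponential weight \cite{K}. Let $Z$ be the difference of two solutions satisfying \eqref{class}. Then $|Z|\les1$ and $\|(y-\tau\partial_y^2)Z\|_{L^2}\les\tau^{1/2}$. It follows that $yZ\to0$ as a distribution when $\tau\to0$, so $Z\to0$ weakly-$*$ in $L^\infty$. For a real cutoff $\psi$ supported in $y\ge\frac12$, integration by parts gives
\[
\int y\psi^2|Z|^2\le\Re\int\psi^2\bar Z(y-\tau\partial_y^2)Z+\tau\int\psi'^2|Z|^2 .
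\]
Hence $\|Z\|_{L^2(y\ge1)}\les\tau^{1/2}$.

Let $\mathcal H=L^2(\min(1,e^{2y})dy)=L^2+L^2(e^{2y}dy)$. Conjugated by $e^y$, the Airy flow $e^{-\tau\partial_y^3/3}$ is a multiplier of modulus $e^{\tau/3-\tau\xi^2}$. It is therefore bounded on $\mathcal H$ for $0\le\tau\le\tau_0$. As $\tau'\to0$, the Fourier transform of $e^y1_{y<1}Z(\tau')$ tends to zero pointwise and boundedly. It follows that $e^{-(\tau-\tau')\partial_y^3/3}Z(\tau')\to0$ in $\mathcal H$ for fixed $\tau>0$. Duhamel's formula now gives
\[
\|Z(\tau)\|_{\mathcal H}\les\int_0^\tau(\tau')^{-2/3}\|Z(\tau')\|_{\mathcal H}\,d\tau'.
\]
Since $\|Z\|_{\mathcal H}$ is bounded, $Z=0$. \qed

\section{Generic failure of modified scattering}\label{s9}

\subsection{Reduction to uniform bounds}

In this section $\sigma\in(0,\frac1{10}]$ is arbitrary. Let $\mathcal F_{K,\sigma}$ be the closed set of data whose solutions satisfy
\begin{equation}\label{FK}
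[f]_{-\sigma}\le K,\qquad\|f\|_{X_t}\le Kt^{\sigma/100}\qquad(t\ge1).
\end{equation}
Suppose that $u$ has a regular profile. By Theorem \ref{thm2}, $W_0=W_\pi=0$, so $|\hat f|\les(d+t^{-1/3})^\gamma$. For small $r>0$, the frequencies $d\les t^{-1/3+r}$ contribute $O(t^{-1/2-c})$ to $u$, by direct integration. By \eqref{L3}, the others contribute $O\big(t^{-1/2}(\omega^{\gamma-1/2}+t^{-3r/4+o(1)})\big)$. Since $\omega\ge t^{-1/3}$, the datum belongs to $\mathcal F_{K,\sigma}$ for some integers $K$ and $1/\sigma$. It therefore suffices to show that $\mathcal F_{K,\sigma}$ has empty interior.

Suppose not, and take a finitely supported $u(0)$ in the interior. In the Schwartz case, choose $s\ge1$ so that the interior contains every Schwartz sequence which is close to $u(0)$ in $\ell^2_s$. Fix $\psi\in C_c^\infty(1,2)$ with integral $1$. For large $R$, let $\tilde u=u+w$ be the solution with
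\[
w_n(0)=\alpha R^{-1}\psi(n/R),\qquad\alpha=R^{-s-3}.
\]
Both $u$ and $\tilde u$ satisfy \eqref{FK}. Put
\[
x=n-2t,\qquad\zeta=\sigma/1000,\qquad T_1=R^{3-\zeta},\qquad T_2=\alpha^{-7},\qquad\nu=R^{-1/2}.
\]
With $g=S(-t)w$, the bound \eqref{FK} gives $|\Lambda g(T_2)|\le2KT_2^{-1/6+\sigma/100}=o(\alpha)$. We reach a contradiction by proving that
\begin{equation}\label{survive}
\hat g(T_2,0)=\alpha(1+o(1))\qquad\text{as }R\to\infty.
\end{equation}

Below, $t\le T_2$, and constants may depend on everything except $R$. A quantity is \emph{negligible} if its $\ell^2$ norm is $O(R^{-N})$ for every $N$. By \eqref{FK}, Gr\"onwall's inequality in $\ell^2$ costs only a fixed power of $R$.

Since the potential $|u|^2$ is real, differentiating the weighted mass gives, for real $r$,
\begin{equation}\label{expw}
\|e^{rn}u(t)\|_2\le e^{2t|\sinh r|}\|e^{rn}u(0)\|_2,
\end{equation}
and the same holds for $\tilde u$. In particular, both solutions decay exponentially on $|n|\ge3(t+R)$. Polynomial weights therefore do not affect negligibility.

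\subsection{Before the front reaches the bump}

Let $w^\circ$ solve \eqref{eq} with data $w(0)$, and let $t\le T_1$. Since $\alpha^2T_1\le R^{-1}$, its $j$th Picard iterate approximates it to within $O(R^{-j})$. Up to negligible errors, that iterate has frequencies $|\xi|\les_jR^{-1+\zeta/4}$. At these frequencies the kernel of $S(t)$ is negligible for $|x|\ge R^{1-\zeta/8}$. By induction, the iterate is negligible outside an $O_j(R^{1-\zeta/8})$ neighborhood of $R\le x\le2R$. Thus $w^\circ$ is negligible outside $R/2\le x\le3R$, and also outside $|\xi|\le\nu$.

By \eqref{expw} with $r=T_1^{-1/3}$, the solution $u$ is negligible on $x\ge R/2$. Hence $u+w^\circ$ solves \eqref{eq} up to a negligible error, and $w-w^\circ$ is negligible. Duhamel's formula for $w^\circ$ gives $\|g(T_1)-w(0)\|_{\ell^2_1}\les T_1^2\alpha^3=o(\alpha)$. Therefore
\begin{equation}\label{T1}
\hat g(T_1,0)=\alpha(1+o(1)),\qquad\|g(T_1)\|_{X_{T_1}}\les aT_1^{1/6},\qquad a:=\alpha R^{\zeta/6}.
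\end{equation}

\subsection{Smoothing near the front}

Let $\Pi_\lambda$ be the multiplier $\chi(\xi/\lambda)$, where $\xi\in[-\pi,\pi]$. Let $t\gtrsim T_1$, $0\le\tau\le t$ and $\nu\le\lambda\les\nu$. Since $t\nu^3\ge R$, repeated integration by parts shows that, up to negligible errors:
\begin{itemize}
\item $S(\tau)\Pi_\lambda$ changes $x$ by $O(t\lambda^2)$;
\item $S(\tau)(1-\Pi_\lambda)$ increases $x$ by at most $t\nu^2-c\tau\lambda^2$.
\end{itemize}
Indeed, for a displacement $X$ the derivative of the phase is $X+2\tau(1-\cos\xi)$.

By \eqref{expw} with $r=\min(t^{-1/3},R^{-1})$, both solutions are negligible on $x\ge t\nu^2$. Combined with \eqref{FK}, this gives
\begin{equation}\label{small}
|u|+|\tilde u|\les_At^{-1/2}\nu^\sigma\qquad\text{on }x\ge-At\nu^2 .
\end{equation}
The same bound holds for $\Pi_\lambda u$ and $\Pi_\lambda\tilde u$.

\begin{lemma}\label{smooth}
For each integer $j\ge0$ and each $A\ge1$ there is $A'\ge1$ such that
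\[
\|(1-\Pi_{A'\nu})u(t)\|_{\ell^2(x\ge-At\nu^2)}\les\nu^{2\sigma j}\qquad(T_1/A\le t\le T_2).
\]
The same holds for $\tilde u$.
\end{lemma}

\begin{proof}
The case $j=0$ is conservation of mass. Assume the statement for $j$ and $2A+2$, with projection $\Pi'$. Apply $1-\Pi_{A'\nu}$ to Duhamel's formula on $[t/2,t]$, with $A'$ large. On $x\ge-At\nu^2$, the free term comes from the region $x\ge t\nu^2$ at time $t/2$, so it is negligible.

The projection annihilates $|\Pi'u|^2\Pi'u$, so we may subtract this expression from the nonlinearity. At time $\tau$, only the region $x\ge-(A+1)t\nu^2\ge-(2A+2)\tau\nu^2$ contributes. There the difference is $O(t^{-1}\nu^{2\sigma}|(1-\Pi')u|)$ by \eqref{small}. Integrating in time gives the statement for $j+1$.
\end{proof}

Call a function on $[T_1,T_2]\times\Z$ \emph{confined} if for each $N$ there is $C$ such that its $\ell^2$ norms outside $|x|\le Ct\nu^2$ and outside $|\xi|\le C\nu$ are both $O(R^{-N})$. We claim that
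\begin{equation}\label{confined}
w\text{ is confined},\qquad\|w\|_2\les\alpha .
\end{equation}
The function $w$ solves the linear equation
\[
\partial_tw+2i\sin D\,w=\mathcal Vw:=-i(|u|^2+|\tilde u|^2)w-iu\tilde u\,\bar w .
\]
Define
\[
w^{(0)}=S(t-T_1)w(T_1),\qquad w^{(j+1)}=\int_{T_1}^tS(t-\tau)\mathcal Vw^{(j)}\,d\tau.
\]
The preceding subsection shows that $w^{(0)}$ is confined. When $\mathcal V$ acts on a confined function, Lemma \ref{smooth} lets us replace $u$ and $\tilde u$ by their projections to $|\xi|\les_N\nu$, with error $O(R^{-N})$. Hence $\mathcal V$ preserves confinement. So does the Duhamel integral, by the first kernel bound. Thus every $w^{(j)}$ is confined, and \eqref{small} gives $\|w^{(j)}\|_2\les_j\alpha(\nu^{2\sigma}\log R)^j$. By Gr\"onwall's inequality, the partial sums of $\sum w^{(j)}$ approximate $w$ to any prescribed order in $R^{-1}$. This proves \eqref{confined}.

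\subsection{Survival of the zero mode}

Let $G=at^{1/6}$, and assume that $\|g\|_{X_t}\le M'G$ on an interval $[T_1,T]\subset[T_1,T_2]$. By \eqref{T1}, this holds initially if $M'$ is large. We argue as in Proposition \ref{diff}. Now each term of $t\partial_tg=tS(-t)\mathcal Vw$ has one argument $g$ and two arguments which are profiles of $u$ or $\tilde u$. Estimate \eqref{gain} holds as before, because $\|g\|_2\les a$.

In the terms (b) and (c), put the weighted profile, respectively an undifferentiated profile, in $\ell^2$. Estimate the other profile in $[\,\cdot\,]_{-\sigma}$ and the remaining argument by \eqref{gain}. By \eqref{FK}, these terms are
\[
\les G\,t^{\sigma/100-\sigma/7}\log t\les R^{-\sigma/5}G .
\]
In the terms (a), use \eqref{wH} and \eqref{confined}. Since $\omega\les\nu$ on $|x|\les t\nu^2$, they are
\[
\les\log t\,\|\omega^{2\sigma}Lw\|_2\les\nu^{2\sigma}G\log R\les R^{-\sigma/5}G .
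\]
Finally, $[t\partial_tg]_{-2\sigma}\les G$. By \eqref{L4}, for $t\le t'\le2t$,
\[
\|n(g(t')-g(t))\|_2+t^{1/6}|\Lambda g(t')-\Lambda g(t)|\les R^{-\sigma/5}G .
\]
There are $O(\log R)$ dyadic intervals in $[T_1,T_2]$. Summing over them closes the bootstrap for large $R$ and gives
\[
|\Lambda g(T_2)-\Lambda g(T_1)|\les\alpha R^{\zeta/6-\sigma/5}\log R=o(\alpha).
\]
Together with \eqref{T1}, this proves \eqref{survive} and hence Theorem \ref{thm3}. \qed

\end{document}
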